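\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[A characterization of the Pearcey process]{Non-intersecting Brownian motions near a cusp: a characterization of the Pearcey process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider infinitely many non-intersecting Brownian motions, indexed by $\Z$ and defined for all times, such as arise in local limits of $N$ paths joining $q$ starting points to $p$ ending points. Suppose that two neighbouring curves separate faster than linearly in the past, that no two separate linearly in the future, and that the far curves do not contract. We prove that the curves then form the Pearcey process, up to scaling, translation and shear. No growth exponent, limit shape or symmetry is assumed. This is the counterpart at a cusp of the Aggarwal--Huang characterization of the Airy line ensemble. The main step is that the last two hypotheses alone force the curves to move as Dyson's Brownian motion. It rests on two Virasoro constraints, total positivity and a coupling argument.
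\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take $N$ Brownian motions on the line, with prescribed initial and final positions, and condition them never to meet. For large $N$ they fill a region of space-time. Where two groups of paths merge, the boundary of this region has a cusp. If the paths join one point to two, the local limit at the cusp is the Pearcey process \cite{BH,TW,BK}, whose gap probabilities satisfy nonlinear PDE's \cite{AvM}. The same process appears for plane partitions \cite{OR}, Wigner-type matrices \cite{EKS} and lozenge tilings of polygons \cite{HYZ}. It is determinantal, with kernel
\begin{equation}\label{pearcey}
K(s,x;t,y)=\frac1{(2\pi i)^2}\int_{X}dw\int_{i\R}dz\,
\frac{e^{\Theta(z;t,y)-\Theta(w;s,x)}}{z-w}
-\mathbf 1_{s>t}\frac{e^{-(x-y)^2/2(s-t)}}{\sqrt{2\pi(s-t)}},
\end{equation}
where $\Theta(z;t,y)=-z^4/4-tz^2/2+yz$. The contour $X$ has one branch from $\infty e^{i\pi/4}$ to $\infty e^{-i\pi/4}$ in $\re w>0$, and one from $\infty e^{-3i\pi/4}$ to $\infty e^{3i\pi/4}$ in $\re w<0$.

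With $q\ge2$ starting points and $p\ge2$ ending points the formulas become much harder to use. Riemann--Hilbert methods have been applied for $p=q=2$ \cite{DKV,DK,DKZ}, edge universality is known for regular data \cite{Hu}, and a matrix model was given in \cite{Ko}. For all $p$ and $q$, Adler, van Moerbeke and Vanderstichelen \cite{AvMV} used Virasoro constraints to show that the gap probability satisfies a PDE. They also stress the problem which lies behind their work: to understand the critical infinite-dimensional diffusions that arise as $N\to\infty$.

One feature of such a diffusion is known in advance, whatever $p$ and $q$ are. A \emph{line ensemble} is a random family of continuous curves $L_j:\R\to\R$, $j\in\Z$, with $L_j>L_{j+1}$. It is \emph{Gibbs} if, given everything else, finitely many consecutive curves on a bounded time interval are standard Brownian bridges conditioned to avoid each other and their two neighbours. This property was introduced by Corwin and Hammond \cite{CH}, and it passes to strictly ordered limits. For ensembles with a top curve, that curve determines the law \cite{DM}, and Aggarwal and Huang \cite{AH} proved that an asymptotically parabolic top curve forces the Airy line ensemble; see also \cite{Di}. At a cusp there is no top curve, and we know of no earlier characterization of the Pearcey process of this kind.

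Our hypotheses are the following, each holding almost surely.
\begin{enumerate}
\item[(A)] For every $j$, $\ (L_j(t)-L_{j+1}(t))/t\to0$ as $t\to+\infty$.
\item[(B)] For all rational $s<t$, $\ \limsup_{|j|\to\infty}|L_j(t)|/|L_j(s)|\ge1$.
\item[(C)] $L_0(t)/|t|\to+\infty$ and $L_1(t)/|t|\to-\infty$ as $t\to-\infty$.
\end{enumerate}

\begin{theorem}\label{thm:P}
There is a Gibbs line ensemble $\PP$ which satisfies {\rm(A)--(C)} and is determinantal with kernel \eqref{pearcey}. Every Gibbs line ensemble satisfying {\rm(A)--(C)} has the law of
\[
t\mapsto \sigma\,\PP\big(\sigma^{-2}(t-t_0)\big)+vt+x_0
\]
for some random vector $(\sigma,t_0,v,x_0)$, with $\sigma>0$, independent of $\PP$.
\end{theorem}

Thus the exponent $3/2$ of the cusp and the exponent $1/3$ of the density are conclusions. A scaling limit of the $q$ to $p$ problem with properties (A)--(C) is Pearcey, even if $p$ and $q$ depend on $N$ or walls are present. We do not prove tightness, or check (A)--(C), for those models.

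Theorem \ref{thm:P} is deduced from a result which needs no assumption on the past. In its statement, $\HH_s$ is the $\sigma$-field generated by the past before time $s$ and the information at infinity; see Section 2.

\begin{theorem}\label{thm:D}
Let $L$ be a Gibbs line ensemble satisfying {\rm(A)} and {\rm(B)}. For almost every $s$, almost surely, $\sum_j(1+L_j(s)^2)^{-1}<\infty$, and there are $\HH_s$-measurable numbers $\lambda_m$ with the following property. Given $\HH_s$, the solution of Dyson's equations
\begin{equation}\label{dbm}
dy_i=dB_i+\Big(\lambda_m+\sum_{|j|\le m,\ j\ne i}\frac1{y_i-y_j}\Big)dt,\qquad y_i(s)=L_i(s),\quad |i|\le m,
\end{equation}
converges in law as $m\to\infty$, locally uniformly, to $L$ on $[s,\infty)$.
\end{theorem}

Infinite Dyson Brownian motions were constructed in \cite{KT,Os,Ts}. Theorem \ref{thm:D} derives the dynamics from the Gibbs property. Hypothesis (A) is necessary for its conclusion, since a gap of \eqref{dbm} is dominated by a Bessel process. Hypothesis (B) is used only in Lemma \ref{kappa}, and we do not know whether it can be dropped.

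The proof of Theorem \ref{thm:D} rests on two facts about the Karlin--McGregor determinant.
\begin{enumerate}
\item It satisfies two Virasoro constraints, for translation and shear. They express multiplication by the position, and differentiation, as positive combinations of boundary terms, and total positivity orders these terms linearly (Section 3).
\item Under (A), the two extremes of this order become proportional when the boundary recedes (Section 4). Here we use a coupling in the spirit of Sheffield's cluster swapping \cite{Sh}.
\end{enumerate}
Together they turn the determinant into a Vandermonde determinant. Section 5 identifies the resulting dynamics, and Section 6 lets $s\to-\infty$. The ensemble $\PP$ is constructed in the appendix.

\section{Non-intersecting Brownian motions between a floor and a ceiling}

Let $p(x,\beta)$ be the transition density, from $(s,x)$ to $(T,\beta)$, of Brownian motion killed on a floor and a ceiling. For $x_{-n}>\dots>x_n$ and $\beta_{-n}>\dots>\beta_n$, the total weight of the non-intersecting families is \cite{KM}
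\begin{equation}\label{km}
h(x)=\det\big[p(x_i,\beta_l)\big]_{|i|,|l|\le n}.
\end{equation}
We use two standard properties of the corresponding probability law. In both, a left end may be \emph{free}, that is, integrated over a given interval against a weight $e^{-z\alpha}d\alpha$.
\begin{enumerate}
\item[(M)] The law increases stochastically when one raises the right ends, the floor, the ceiling or the end points of the (possibly degenerate) intervals for the left ends, or when one lowers $z$. This is \cite[Lemmas 2.6, 2.7]{CH}; the same monotone coupling handles free ends.
\item[(LC)] The law has a log-concave density with respect to a Gaussian measure, and so does the solution of \eqref{dbm}. Hence $h$ and the laws of linear functionals are log-concave. If $F$ is $c$-Lipschitz for the Cameron--Martin norm, then $\E e^{\theta(F-\E F)}\le e^{\theta^2c^2/2}$ \cite{FU}. In particular the centred increment of a curve over a time $t$ is sub-Gaussian with variance $t$, uniformly in all data. This use of log-concavity goes back to Wu \cite{Wu}.
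\end{enumerate}

Let $L$ be Gibbs. Put
\[
\F_n=\sigma\big(L_j(r):|j|>n\text{ or }|r|\ge n\big),\qquad
\HH^n_t=\F_n\vee\sigma\big(L(r):r\le t\big),\qquad \HH_t=\bigcap_n\HH^n_t ,
\]
completed as usual. These filtrations are right-continuous. Let $h^n_t$ be the weight \eqref{km} from time $t$ to time $T=n$, with $\beta=L(n)$, floor $L_{n+1}$ and ceiling $L_{-n-1}$. In the filtration $\HH^n$, the curves with $|i|\le n$ are Brownian motions with drifts $b^n_i(t)=\partial_i\log h^n_t(L(t))$.

\begin{lemma}\label{limit}
Fix $s$ and $m$, and let $x=L(s)$. Let $x'$ range over the ordered configurations which agree with $x$ for $|j|>m$. Almost surely, $h^n_s(x')/h^n_s(x)$ converges locally uniformly to a positive log-concave function $H_s(x')$, which is differentiable at $x$. For a fixed vector $v$ and $n$ large, on the event that $x+v$ is such a configuration,
\begin{equation}\label{proj}
H_s(x+v)=\E\big[h^n_s(x+v)/h^n_s(x)\,\big|\,\HH_s\big].
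\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal K_n$ be generated by $\F_n$, by all curves up to time $s-1$, and by the curves with $|j|>m$ up to time $s$. Given $\mathcal K_n$, the central coordinates at time $s$ have a density $\pi_n$ proportional to $fh^n_s$. Here $f>0$ is their weight on $[s-1,s]$, and does not depend on $n$.

The $\pi_n$ form a reverse martingale. So they converge almost everywhere to the conditional density $\pi_\infty>0$ given $\bigcap\mathcal K_n$. Log-concavity of $h^n_s$ makes the convergence locally uniform. A concave function is differentiable almost everywhere, and $x$ has density $\pi_\infty$, so $H_s$ is differentiable at $x$.

By Bayes' formula, the ratios $h^n_s(x+v)/h^n_s(x)$ form a reverse martingale for $(\HH^n_s)_n$. Their conditional expectation given $\bigcap\mathcal K_n$ and the central curves up to time $s$ is $H_s(x+v)<\infty$. This $\sigma$-field lies in $\HH_s$, so reverse martingale convergence applies and gives \eqref{proj}.
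\end{proof}

\begin{lemma}\label{sde}
The functions $b_i(t)=\partial_i\log H_t(L(t))$ are locally square integrable, and $dL_i=dB_i+b_i\,dt$ with independent $\HH$-Brownian motions $B_i$.
\end{lemma}

\begin{proof}
Fix $[s,t]$ and $i$. Replace $L_i$ on $[s,t+2]$ by an independent Brownian motion up to time $t+1$, followed by a bridge. The law of $L$ is absolutely continuous with respect to the law so obtained, under which $L_i$ is an $\HH^n$-Brownian motion on $[s,t]$ for all large $n$. By Doob's inequality, the suprema of the density processes and of their inverses are tight uniformly in $n$. By Girsanov's theorem, so is $\int_s^t(b^n_i)^2$. Lemma \ref{limit} and concavity give $b^n_i\to b_i$ almost everywhere. Hence $\int b^n_i\to\int b_i$ in probability, and the $\HH^n$-Brownian motions $L_i-\int b^n_i$ converge to the $B_i$.
\end{proof}

\section{Virasoro constraints}

In this section $n$, $s$, $x$ and the boundary data are fixed. Extend $h$ antisymmetrically. Write $x^{i,\alpha}$ for $x$ with $x_i$ replaced by $\alpha$, and set
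\[
\ell_i(\alpha)=h(x^{i,\alpha})/h(x).
\]
For nonnegative functions on an interval, write $f\preceq g$ if $f(\alpha)g(\alpha')\ge f(\alpha')g(\alpha)$ whenever $\alpha<\alpha'$. For $m<n$, let $\mathcal C_m$ be the convex cone of functions $f\ge0$ on $(x_{m+1},x_{-m-1})$ with
\[
|\ell_{m+1}|\preceq f\preceq|\ell_{-m-1}| .
\]

\begin{proposition}\label{vir}
Let $|i|\le m<|j|\le n$, let $D=\sum_{|l|\le m}\partial_l$, and put
\[
q_m(\alpha)=-\frac{(D\log|h|)(x^{0,\alpha})-(D\log h)(x)}{\alpha-x_0}.
\]
The functions $|\ell_j(\alpha)|$, $\ |(\alpha-x_i)\ell_i(\alpha)|$ and $\ q_m(\alpha)\,|(\alpha-x_0)\ell_0(\alpha)|$ belong to $\mathcal C_m$.
\end{proposition}

\begin{proof}
The assertions are preserved by pointwise limits of the log-concave function $h$. So we may assume that the floor and the ceiling act only at finitely many times in $(s,T)$. They then consist of finitely many points.

\emph{Total positivity.} Consider the following \emph{sinks}, listed from top to bottom:
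\begin{itemize}
\item $x_{-m-1},x_{-m-2},\dots,x_{-n}$;
\item the ceiling points, by increasing time;
\item the points at time $T$, downwards;
\item the floor points, by decreasing time;
\item $x_n,x_{n-1},\dots,x_{m+1}$.
\end{itemize}
A sink $Q$ of the three middle types gives a column $p(\cdot,Q)$. A sink $x_j$ gives a column whose only nonzero entry is $\pm1$, in row $x_j$. Its sign is chosen so that expansion along the column deletes that row without changing the sign.

Add to \eqref{km} one or two rows in $(x_{m+1},x_{-m-1})$ and as many sinks, and put rows and columns in order. The determinant is the weight of a set of non-intersecting families, so it is nonnegative. Let $U_Q(\alpha)$ be the determinant with the extra row $\alpha$ and the extra sink $Q$, divided by $h(x)$. If $Q'$ is above $Q$ and $\alpha'>\alpha$, the Desnanot--Jacobi identity shows that
\[
U_{Q'}(\alpha')U_Q(\alpha)-U_{Q'}(\alpha)U_Q(\alpha')
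\]
is the determinant with both rows and both sinks, divided by $h(x)$. Thus $U_Q\preceq U_{Q'}$. Since $U_{x_j}=|\ell_j|$, every $U_Q$ lies in $\mathcal C_m$. So does $\lim_{Q\to\beta_l}U_Q/|Q-\beta_l|$, which we denote by $U_{\beta_l}$.

\emph{Boundary derivatives.} Let $\xi$ range over the floor points, the ceiling points, the $\beta_l$, and the $x_j$ with $|j|>m$. Let $t_\xi$ be the time of $\xi$, and $\partial_\xi$ the derivative in its height. Each $\partial_\xi$ changes the kernel $p$ by a term of rank one. Let $G(\alpha,\xi)=p(\alpha,\xi)-\sum_l\ell_l(\alpha)p(x_l,\xi)$. Differentiation of $\ell_i(\alpha)=\sum_lp(\alpha,\beta_l)(P^{-1})_{li}$, where $P$ is the matrix in \eqref{km}, gives
\[
\partial_\xi\ell_i(\alpha)=
\begin{cases}
\mp\, G(\alpha,\xi)\,\ell_i(\xi)&\text{at a floor, respectively ceiling, point},\\
\partial_\beta G(\alpha,\beta_l)\,(P^{-1})_{li}&\text{at }\beta_l,\\
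-\ell_j(\alpha)\,\ell_i'(x_j)&\text{at }x_j .
\end{cases}
\]
Here $\ell_i(\xi)$ is defined with the row $p(\xi,\cdot)$ in place of row $i$. In each case the factor depending on $\alpha$ is $\pm U_\xi(\alpha)$. It changes sign exactly at the points $x_l$, as does $(\alpha-x_i)\ell_i(\alpha)$. Putting rows and columns in order shows that the product is nonnegative for $\alpha$ just above $x_i$. Therefore
\begin{equation}\label{bd}
\partial_\xi\ell_i(\alpha)=\operatorname{sgn}\big((\alpha-x_i)\ell_i(\alpha)\big)\,c_{i\xi}\,U_\xi(\alpha),\qquad c_{i\xi}\ge0 .
\end{equation}

\emph{The constraints.} Adding $\lambda(t-s)$ to all heights multiplies $\ell_i(\alpha)$ by $e^{\lambda(\alpha-x_i)}$. Adding a constant leaves it unchanged. Differentiating these two statements gives
\begin{equation}\label{constraints}
\sum_\xi(t_\xi-s)\,\partial_\xi\ell_i=(\alpha-x_i)\ell_i,\qquad
\sum_\xi\partial_\xi\ell_i=-(\partial_\alpha+D)\ell_i .
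\end{equation}
By \eqref{bd}, the second and third functions in the statement are nonnegative combinations of the $U_\xi$.
\end{proof}

\section{Emergence of the Vandermonde determinant}

We now compare the two extreme elements of $\mathcal C_m$. Fix $K<J<n$. Replace $x_{-K},\dots,x_K$ by $2K+2$ free left ends in $(x_{K+1},x_{-K-1})$, with $z=0$. There is now one left end too many. Omit $x_{-J}$ to obtain a system $Y^+$, or omit $x_J$ to obtain a system $Y^-$. Let $Y^{+,\varepsilon}$ be $Y^+$ with $z=\varepsilon$.

\begin{lemma}\label{block}
The free ends of $Y^+$ dominate those of $Y^-$ stochastically. Conversely, let $\varepsilon>0$ and $J\ge J(K,\varepsilon)$, and suppose that $\beta_{l-1}-\beta_l\le\varepsilon(T-s)$ for $|l|\le J$. Then there is a coupling in which, with probability at least $1-\varepsilon$, each free end of $Y^{+,\varepsilon}$ exceeds the corresponding one of $Y^-$ by at most $\varepsilon$. The number $J(K,\varepsilon)$ depends on no other data.
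\end{lemma}

\begin{proof}
Delete the bottom curve of $Y^+$ and the top curve of $Y^-$. This lowers the first system and raises the second. The remaining data are ordered, so (M) gives the first claim.

Label the curves by the positions of their left ends in the common list. The labels strictly between those of $x_{-J}$ and $x_J$ form the \emph{band}. In the band, curve $i+1$ of $Y^{+,\varepsilon}$ and curve $i$ of $Y^-$ have the same right end. Apply (M) with the curves matched by their right ends. We obtain $Y\sim Y^{+,\varepsilon}$ and $Y''\sim Y^-$ with $Y_{i+1}\le Y''_i$ in the band. Let $Y'\sim Y^-$ be independent of both, and put
\[
V_i(t)=Y'_i(t)+\varepsilon(1+t-s).
\]
Then $V$ is a non-intersecting system whose free ends have weight $z=\varepsilon$. In the band, its left and right data are at least those of $Y$.

Call $i$ a \emph{cut} if $V_i>Y_{i+1}$ on $[s,T]$. This happens as soon as $\|Y'_i-Y''_i\|<\varepsilon$, where $\|f\|=\sup_t|f(t)|/(1+t-s)$.

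Consider $r$ labels in the band with fixed left ends. By (LC), the curves $Y'_i-\E Y'_i$ are tight for this norm, uniformly in all data, including $T$. So there are $M=M(\varepsilon)$ sets of diameter $\varepsilon/2$ which together carry probability at least $1/2$. Hence $\|Y'_i-Y''_i\|\le\varepsilon/2$ with probability at least $1/(4M)$. The variable
\[
F=\frac1r\sum_i\big(1-\|Y'_i-Y''_i\|/\varepsilon\big)_+
\]
has mean at least $1/(8M)$. Its Lipschitz constant is at most $1/(\varepsilon\sqrt r)$. By (LC), $F=0$ has probability at most $64M^2/(\varepsilon^2r)$. So for large $J$, with probability at least $1-\varepsilon$, the band contains a cut above the free curves and a cut below them.

Let $a$ and $b$ be the outermost cuts on these two sides. Condition on $(a,b)$ and on the curves of $Y$ and $V$ with labels outside $[a+1,b]$. The failure of the cuts further out concerns only these curves. The two inner blocks are thus independent non-intersecting systems, subject to the extra constraints $Y_{a+1}<V_a$ and $V_b>Y_{b+1}$. The block of $Y$ has floor $Y_{b+1}$ and ceiling $\min(Y_a,V_a)$. The block of $V$ has floor $\max(V_{b+1},Y_{b+1})$ and ceiling $V_a$. By (M), they can be coupled so that $Y\le V$.
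\end{proof}

\begin{proposition}\label{vdm}
Let $L$ be Gibbs and satisfy {\rm(A)}. Fix $s$ and let $x=L(s)$. Almost surely $\sum_j(1+x_j^2)^{-1}<\infty$, and there is $\kappa=\kappa(s)\ge0$ such that, for all $m$,
\begin{equation}\label{product}
H_s(x')=\mathrm{const}\cdot\prod_{-m\le i<j\le m}(x'_i-x'_j)\prod_{|i|\le m}w_m(x'_i).
\end{equation}
Here $F_m=w_m'/w_m$ satisfies
\begin{equation}\label{field}
\frac{F_m(\alpha)-F_m(\alpha')}{\alpha-\alpha'}=-\sum_{|j|>m}\frac1{(\alpha-x_j)(\alpha'-x_j)}-\kappa .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{limit}, the functions $\ell_i$ of Section 3, formed with $h^n_s$, converge as $n\to\infty$. We keep the notation for the limits. They satisfy Proposition \ref{vir}, its last assertion at points of differentiability. Since $h$ is a determinant, replacing the coordinates $x_i$, $i\in I$, by points $\alpha_l$ multiplies it by $\det[\ell_i(\alpha_l)]$. This also passes to the limit.

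Normalize $\ell_J$ and $\ell_{-J}$ at a point $\alpha_*$ different from the $x_j$. On $(x_{K+1},x_{-K-1})$ we have
\[
|\ell_J|\preceq|\ell_{J+1}|\preceq|\ell_{-J-1}|\preceq|\ell_{-J}|\qquad(J>K).
\]
So the normalized functions converge pointwise, with domination, as $J\to\infty$. Call the limits $u_-$ and $u_+$ respectively. They vanish only at the $x_j$.

As $n\to\infty$ and then $J\to\infty$, the laws of the free ends of $Y^\pm$ converge to laws $\mu_\pm$. The density of $\mu_\pm$ is proportional to the absolute value of the determinant of $\ell_{-K},\dots,\ell_K,u_\pm$. By (A), the hypothesis of Lemma \ref{block} holds for fixed $J$ and large $T=n$. Let $n\to\infty$, $J\to\infty$ and $\varepsilon\to0$ in that lemma. Then $\mu_+$ and $\mu_-$ dominate each other, so they are equal. Their densities are log-concave, hence continuous. Setting $2K+1$ of the variables equal to $x_{-K},\dots,x_K$ gives $u_+=u_-=:u$.

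Consequently any sequence of nonzero $f_m\in\mathcal C_m$, normalized at $\alpha_*$, converges pointwise to $|u|$. Proposition \ref{vir} gives
\[
\ell_i(\alpha)=c_i\,\frac{u(\alpha)}{\alpha-x_i}.
\]
Cauchy's determinant now yields \eqref{product}, with $w_m(\alpha)=u(\alpha)/\prod_{|j|\le m}(\alpha-x_j)$.

By \eqref{product}, $q_m(\alpha)=-(F_m(\alpha)-F_m(x_0))/(\alpha-x_0)$ for almost every $\alpha$. Hence
\[
q_m(\alpha)=q_{m+1}(\alpha)+\sum_{|j|=m+1}\frac1{(\alpha-x_j)(x_0-x_j)} .
\]
Proposition \ref{vir} says that $q_m\ge0$. So the series over $j$ converges, and $q_m$ decreases to a limit. The same proposition shows that $q_m(\alpha)/q_m(\alpha')\to1$, so the limit is a constant $\kappa$. This is \eqref{field} for $\alpha'=x_0$, and the general case follows by subtraction.
\end{proof}

\section{Identification of the dynamics}

In this section we prove Theorem \ref{thm:D}, writing $x_i(t)=L_i(t)$. By Lemma \ref{sde} and Proposition \ref{vdm}, the gap $g_i=x_i-x_{i+1}$ satisfies
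\begin{equation}\label{gap}
dg_i=dB_i-dB_{i+1}+\Big(\frac2{g_i}-\sum_{j\ne i,i+1}\frac{g_i}{(x_i-x_j)(x_{i+1}-x_j)}-\kappa g_i\Big)dt .
\end{equation}
In particular $\kappa$ is locally integrable. The following comparison of gaps is of a known type; compare \cite{Ts,AH}.

\begin{lemma}\label{compare}
Let $I$ be a finite interval of $\Z$, and let $\bar\kappa$ be adapted with $0\le\bar\kappa\le\kappa$. Let
\[
dy_i=dB_i+\sum_{j\in I\setminus\{i\}}\frac{dt}{y_i-y_j}-\bar\kappa\,y_i\,dt,\qquad y_i(s)=x_i(s),\quad i\in I.
\]
Then the gaps of $y$ are at least those of $x$ for $t\ge s$, and they decrease as $I$ grows.
\end{lemma}

\begin{proof}
The gaps of $y$ satisfy \eqref{gap} with $j\in I$ and with $\bar\kappa$ in place of $\kappa$. That drift is locally Lipschitz, and nondecreasing in the other gaps. For $x$, or for a larger $I$, the drift has additional nonpositive terms. The noise cancels in the differences, and Gronwall's lemma applies to their positive parts.
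\end{proof}

\begin{lemma}\label{kappa}
Almost surely, $\kappa(t)=0$ for almost every $t$.
\end{lemma}

\begin{proof}
Fix rational $s<t$. Let $\bar\kappa$ be $\kappa$, cut off when $\int_s\kappa$ reaches $1$, and put $\Lambda(r)=\exp(-\int_s^r\bar\kappa)$. Take $I=[0,j]$ or $[j,0]$ in Lemma \ref{compare}. Then $y/\Lambda$ is a Dyson Brownian motion run with the clock $\int\Lambda^{-2}$. By the matrix representation and Weyl's inequality, its particles move by at most $C\sqrt{|j|}$, outside an event of probability $e^{-|j|}$. So, almost surely for large $|j|$,
\[
|x_j(t)-x_0(t)|\le\Lambda(t)\,|x_j(s)-x_0(s)|+2C\sqrt{|j|}.
\]
Since $\sum(1+x_j(s)^2)^{-1}<\infty$, we have $\sqrt{|j|}=o(|x_j(s)|)$. Hypothesis (B) forces $\Lambda(t)=1$.
\end{proof}

From now on $s$ is a time at which $\kappa(s)=0$ almost surely. Let $y=y^m$ be the process of Lemma \ref{compare} with $I=[-m,m]$ and $\bar\kappa=0$.

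\begin{lemma}\label{gaps}
Almost surely, each gap of $y^m$ converges locally uniformly to that of $x$.
\end{lemma}

\begin{proof}
We treat $g=x_0-x_1$; the other gaps are identical. For $j\ne0,1$, let $d_j$ be the distance from $x_j$ to $\{x_0,x_1\}$. Define $\tilde g$ and $\tilde d_j$ in the same way for $y$, with $\tilde d_j=\infty$ for $|j|>m$. Then $\tilde g\ge g$ and $\tilde d_j\ge d_j$. For $\varepsilon>0$ put
\[
\Gamma(g,d)=\sum_j\frac1{d_j(d_j+g)},\qquad
\Psi(g,d)=\Big(1+\frac{2\varepsilon}g\Big)\prod_j\Big(1-\frac{\varepsilon(g+\varepsilon)}{d_j(d_j+g)}\Big).
\]
Let $v$ be the vector which raises $x_0$ and lowers $x_1$ by $\varepsilon$. By \eqref{product} and \eqref{field}, $H_t(x(t)+v)=\Psi(g,d)$ whenever $\kappa(t)=0$.

Fix $t_1>s$. Let $\tau\le t_1$ be the first time that one of $g$, $d_{-1}$, $d_2$ is at most $2\varepsilon$. We work on the event $\tau>s$. Before $\tau$, neither the path nor its translate by $v$ has a collision. Translation preserves Wiener measure, so $h^n_t(x(t)+v)/h^n_t(x(t))$, stopped at $\tau$, is a positive $\HH^n$-martingale. By \eqref{proj}, there is a positive right-continuous $\HH$-martingale $M$ with
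\[
M_t=\Psi(g(t),d(t))\quad\text{for $t=s$ and for almost every } t<\tau .
\]
Also $\tilde M=\Psi(\tilde g,\tilde d)$ is a martingale up to $\tau$. Indeed it is bounded, and it is the ratio of the Vandermonde determinants at $y+v$ and at $y$.

Let $\rho$ be the minimum of $\tau$ and the first time that $\tilde g\ge1/\varepsilon$ or $M\le\delta$. Constants $C$ below depend only on $\varepsilon$ and $\delta$. The process $Z=\Psi(g,\tilde d)-M$ is right-continuous and nonnegative up to $\rho$. For almost every $t<\rho$,
\[
Z\ge M\big(e^{\varepsilon(g+\varepsilon)\Delta}-1\big)\ge\Delta/C,\qquad\text{where }\Delta=\Gamma(g,d)-\Gamma(g,\tilde d)\ge0 .
\]
The function $g\mapsto g\,\Gamma(g,\tilde d)$ is increasing. So \eqref{gap} gives
\begin{equation}\label{gr}
\tfrac{d}{dt}(\tilde g-g)\le g\,\Delta\le CZ .
\end{equation}
On the relevant range, $|\partial_g\Psi|\le C(1+\Gamma)e^{-\varepsilon^2\Gamma}\le C$. Hence $Z\le\tilde M-M+C(\tilde g-g)$. Optional stopping and \eqref{gr} give
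\[
\E Z_{t\wedge\rho}\le\E(\tilde M_s-M_s)+C\int_s^t\E Z_{r\wedge\rho}\,dr .
\]
The first term tends to $0$ as $m\to\infty$, because $\sum d_j(s)^{-2}<\infty$. By Gronwall's lemma and \eqref{gr}, $\sup_{t\le\rho}(\tilde g-g)\to0$ in probability.

Finally, $\rho=t_1$ with high probability, uniformly in $m$, if $\varepsilon$ and then $\delta$ are small. This is because $\tilde g$ decreases in $m$, and because a martingale with positive terminal value has a positive infimum. Monotonicity in $m$ gives almost sure convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
It remains to identify the common motion of the curves. We work conditionally on $\HH_s$, under which $x$ is still Gibbs on $(s,\infty)$.

The drift $\sum_j(y_0-y_j)^{-1}$ of $y_0$ is a local martingale. Its quadratic variation has density at most
\[
2\Big(\sum_j(y_0-y_j)^{-2}\Big)^2\le2\Big(\sum_j(x_0-x_j)^{-2}\Big)^2 .
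\]
This is bounded by a constant for almost every $t<\rho$, since there $M>\delta$. Subtract from $y^m$ the linear function given by the initial value of this drift. The resulting processes are tight.

Let $(x,y^\infty)$ be a joint limit in law. By Lemma \ref{gaps}, $x_i=y^\infty_i+c$ for a continuous process $c$ which does not depend on $i$. In particular $y^\infty$ is strictly ordered, and so it is Gibbs.

By (LC), the average of $k$ consecutive curves at time $t$ has variance at most $(t-s)/k$. This holds for $y^m$, and for $x$ given $\HH^n_s$, and it passes to both limits. Thus $\operatorname{Var}c(t)\le4(t-s)/k$ for all $k$, and $c$ is deterministic.

Now both $x$ and $x-c$ are Gibbs. Resample $x_0$ on a compact interval. A Brownian bridge, and a bridge with the same end points shifted by the non-affine part of $c$, have the same law when conditioned to lie in a nonempty open tube. By the Cameron--Martin theorem, $c$ is affine. Choosing $\lambda_m$ so that the medians of $y_0(s+1)$ and $x_0(s+1)$ agree gives convergence of the whole sequence.
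\end{proof}

\section{The case of a cusp}

We prove the second assertion of Theorem \ref{thm:P}. A Gibbs law is a mixture of extremal ones, for which $\bigcap\F_n$ is trivial \cite{Dy}. Almost every component inherits (A)--(C). So let $L$ be extremal.

\subsection{Approximation by finite systems}
We have $\bigcap_T\HH_{-T}\subset\bigcap\F_n$. Hence conditional probabilities given $\HH_{-T}$ converge almost surely to unconditional ones. Take times $-T_k\to-\infty$ as in Theorem \ref{thm:D}, fix a typical outcome, and take $m=m_k$ large. We obtain finite Dyson Brownian motions $y=y^{(k)}$, with drift $\lambda$, started at time $-T=-T_k$ from deterministic points $\alpha_j$, such that:
\begin{itemize}
\item $y\to L$ in law;
\item $\alpha_0/T\to+\infty$ and $\alpha_1/T\to-\infty$;
\item for each $K$, the variable
\[
V_K=\sup_{0\le r\le T}\max\big(y_1(-r)+Kr,\ Kr-y_0(-r),\ 0\big)
\]
is less than a constant $C_K$ with probability at least $2/3$, for all large $k$.
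\end{itemize}
The last two properties come from (C). By (LC), $y_0(0)$ and $y_1(0)$ are bounded in $L^2$, and $y_i(-r)-\E y_i(-r)$ has $L^2$ norm $O(1+\sqrt r)$ for $i=0,1$. Hence $\E y_1(-r)\le C-(K+1)r$ and $\E y_0(-r)\ge(K+1)r-C$. The sub-Gaussian bound on increments then shows that each $V_K$ is bounded in $L^2$.

Put $u(\alpha)=e^{\lambda\alpha}\prod_j(\alpha-\alpha_j)$, $a_j=-\alpha_j/T$, and
\[
\Phi(w)=e^{Tw^2/2}\,\frac{u(-Tw)}{u(0)},\qquad
\chi(w)=\frac{\Phi'(w)}{\Phi(w)}=Tw-\lambda T+\sum_j\frac1{w-a_j}.
\]
Since $\min|a_j|\to\infty$, we have, locally uniformly in $\mathbb C$,
\begin{equation}\label{cubic}
\chi(w)=c_0+c_1w+c_2w^2-c_3w^3\big(1+o(1)\big),\qquad c_3=\sum_ja_j^{-4},
\end{equation}
with real coefficients depending on $k$.

\subsection{A test particle in the gap}
For $f\in\R$, let $\alpha$ have density proportional to $|u(\alpha)|e^{-f\alpha}$ on $(\alpha_1,\alpha_0)$. Put $X(f)=\E(\alpha+fT)$.

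\begin{lemma}\label{test}
For each $f$, $X(f)$ is bounded and $\E(\alpha+fT)^2\le T+O(1)$ as $k\to\infty$. For each $r>0$ there is $C_r$, independent of $f$, such that for large $k$ we have $X(f)\ge rf-C_r$ for $f\ge0$ and $X(f)\le rf+C_r$ for $f\le0$.
\end{lemma}

\begin{proof}
Realize $y$ as the spectrum of a Hermitian Brownian motion with drift $\lambda$. Add a row and a column, with initial diagonal entry $\alpha$. The new eigenvalues form a Dyson Brownian motion which interlaces with $y$. Let $Z(r)$ be the one between $y_1$ and $y_0$ at time $-r$, so that $Z(T)=\alpha$.

The factor $|u(\alpha)|$ cancels the dependence on $\alpha$ in the Vandermonde normalization of the new process. So, given $Z(0)$ and the other new curves, $Z$ is a Brownian motion with drift $-f$, conditioned to stay between its two neighbours. These lie below $y_1$ and above $y_0$.

A Brownian motion which starts at distance at least $1$ from a line receding at unit speed, and is conditioned to avoid it, has its mean displaced by at most a universal constant. Indeed, under the conditioning for all time, the distance $R$ has drift $\coth R$, and $\E\int(\coth R-1)\,dt$ is bounded.

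Let $K=|f|+1$. Remove the ceiling, raise the floor to $V_K-(f+1)r$, and raise the starting point to $\max(Z(0),V_K+1)$. By (M), the conditional mean of $Z(T)+fT$ is at most $\max(y_0(0),V_K+1)+C$. There is a symmetric lower bound. The conditional variance is at most $T$, by (LC). This proves the first sentence.

For $f\ge0$, argue in the same way on $[r,T]$, removing the floor and using $V_1$ to bound the ceiling. This gives
\[
X(f)\ge\E\min\big(y_1(-r),-V_1-1\big)+rf-C.
\]
The case $f\le0$ is symmetric.
\end{proof}

\begin{lemma}\label{coeff}
Along a subsequence, $\chi$ converges locally uniformly to a real cubic polynomial with negative leading coefficient.
\end{lemma}

\begin{proof}
The variable $w=-\alpha/T$ has a log-concave density $\nu$ proportional to $|\Phi(w)|e^{-T(w-f)^2/2}$. It vanishes at both ends of its support. Since $\nu'/\nu=\chi-T(w-f)$, we get
\[
\int\chi\,\nu\,dw=-X(f).
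\]
By Lemma \ref{test}, $w-f$ has $L^2$ norm $O(T^{-1/2})$. By log-concavity,
\[
\int_{|w-f|>1}|\chi|\,\nu\,dw\le\int_{|w-f|>1}\big(T|w-f|\,\nu+|\nu'|\big)dw\longrightarrow0 .
\]
Let $N_k=|c_0|+|c_1|+|c_2|+c_3$. If $N_k\to\infty$, then by \eqref{cubic} $\chi/N_k$ has a nonzero polynomial limit along a subsequence. Its value at each $f$ is $-\lim X(f)/N_k=0$, which is absurd. So $\chi$ converges along a subsequence to a polynomial $P$ of degree at most three, with $P(f)=-\lim X(f)$. By Lemma \ref{test}, $P(f)/f\to-\infty$ as $f\to\pm\infty$. Thus $P$ is cubic, with negative leading coefficient.
\end{proof}

\subsection{Convergence of the kernel}
A finite Dyson Brownian motion is determinantal \cite{Jo,KT}. Its kernel is
\[
\sum_j\frac{e^{-(x-\alpha_j)^2/2(s+T)}}{\sqrt{2\pi(s+T)}}\;
\E\,\frac{u(y+iW)}{u'(\alpha_j)(y+iW-\alpha_j)},
\]
where $W$ is a centred Gaussian variable of variance $t+T$, minus the same heat kernel term as in \eqref{pearcey}. Write the sum as a contour integral and rescale both variables by $-T$. Up to a factor tending locally uniformly to $1$, the sum equals
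\begin{equation}\label{kernel}
\frac1{(2\pi i)^2}\oint dw\int_{i\R}dz\,
\frac{\Phi(z)\,e^{-t'z^2/2+y'z}}{\Phi(w)\,e^{-s'w^2/2+x'w}}\,\frac1{z-w}.
\end{equation}
Here $(t',y')=\frac T{T+t}(t,y)$, similarly for $(s',x')$, and $w$ encircles the $a_j$ counterclockwise.

\begin{lemma}\label{conv}
If $\min|a_j|\to\infty$ and $\chi\to P$ as in Lemma \ref{coeff}, then \eqref{kernel} converges locally uniformly to the same integral with $\Phi=\exp\int_0P$ and with $w$ on $X$.
\end{lemma}

\begin{proof}
We treat the loop around the positive $a_j$; the other loop is symmetric. On it, $\frac1{z-w}=-\int_0^\infty e^{-r(w-z)}dr$. Its contribution is therefore
\begin{equation}\label{split}
-\int_0^\infty\psi(y'+r)\,\varphi(x'+r)\,dr ,
\end{equation}
where $\psi$ and $\varphi$ are the single integrals in $z$ and in $w$, each divided by $2\pi i$.

On the imaginary axis, $|\Phi(i\eta)|=e^{-c_1\eta^2/2-\omega(\eta)}$, where
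\[
\omega(\eta)=\tfrac12\sum_j\big(\eta^2/a_j^2-\log(1+\eta^2/a_j^2)\big).
\]
The ratio $\omega(\eta)/\eta^2$ increases in $|\eta|$, and $\omega$ converges pointwise to a positive multiple of $\eta^4$. So $\Phi$ is eventually dominated by a multiple of any prescribed Gaussian. Hence $\psi$ converges uniformly on $\R$.

Write the integrand of $\varphi(x'+r)$ as $e^{-S(w)-rw}$, so that $S'=\chi-s'w+x'$. Let $\gamma(\theta)=\theta+i\eta(\theta)$, where
\[
\eta(\theta)=\inf\Big\{\eta\ge0:\ \sum_j\frac1{(\theta-a_j)^2+\eta^2}\le T-s'\Big\}.
\]
By Biane \cite{Bi}, $\gamma$ is a continuous curve which avoids the $a_j$, and $S'(\gamma(\theta))$ is real and increasing in $\theta$.

Fix a large $U$. Deform the loop into the vertical segment from $\gamma(U)$ to $\overline{\gamma(U)}$, together with the tails $\theta\ge U$ of $\gamma$ and $\bar\gamma$. As $k\to\infty$, $\gamma(U)$ converges to a point $(1+o_U(1))\,2Ue^{i\pi/3}$. At that point the limits of $S'$ and of $\re S$ are positive, of orders $U^3$ and $U^4$. Along the tail, $\re S$ increases and $1/(S'+r)$ is positive and decreasing. One integration by parts gives
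\[
\Big|\int_{\gamma,\ \theta\ge U}e^{-S(w)-rw}dw\Big|\le\frac{2e^{-\re S(\gamma(U))-rU}}{S'(\gamma(U))}.
\]
The integral over the segment converges, and it is $O(e^{-rU})$. Let $k\to\infty$ and then $U\to\infty$ in \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
We have $L_j(t)\to\mp\infty$ as $j\to\pm\infty$, by Proposition \ref{vdm}. So the point processes of $y$ at finitely many times converge to those of $L$. By Lemmas \ref{coeff} and \ref{conv}, $L$ is determinantal, with $\log\Phi$ a quartic polynomial having negative leading coefficient.

A real affine change of $z$ and $w$ removes the cubic term and normalizes the quartic one. It amounts to a shear and a Brownian scaling. The quadratic and linear terms are removed by translations of time and space. After these operations the kernel is conjugate to \eqref{pearcey}.

The point configurations at rational times determine the curves, and (C) determines their labels. So $L$ is an image of the ensemble $\PP$ of Proposition \ref{exist}. Integrating over the extremal components completes the proof.
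\end{proof}

\appendix
\section{The Pearcey line ensemble}

\begin{proposition}\label{exist}
There is a Gibbs line ensemble which is determinantal with kernel \eqref{pearcey} and satisfies {\rm(A)--(C)}.
\end{proposition}

\begin{proof}
Let $T=\sqrt{2N}$. Let $y$ be Dyson's Brownian motion with $N$ particles started from each of $\pm T^{3/2}$ at time $-T$, as in \cite{TW}. Give the upper group the labels $j\le0$. Then
\[
\Phi(w)=e^{Tw^2/2}(1-w^2/T)^N\longrightarrow e^{-w^4/4},
\]
so Lemma \ref{conv} applies. We also use the following result of Dai, Xu and Zhang \cite{DXZ}. At each time, the number of Pearcey points in $(-R,R)$ has mean asymptotic to $cR^{4/3}$, with $c>0$ independent of the time, and variance $O(\log R)$.

\emph{The counting function.} Let $n(t,\xi)$ be the number of particles above $\xi$, minus $N$. At time $t$, split the kernel as $K^\uparrow+K^\downarrow$ according to the two starting points. These are idempotents of trace $N$, with product zero. Put $E=\mathbf 1_{x>\xi}K^\downarrow-\mathbf 1_{x<\xi}K^\uparrow$. Then $\mathbf 1_{x>\xi}K=K^\uparrow+E$, whence
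\[
\E\,n=\tr E,\qquad
\operatorname{Var}n=\tr(\mathbf 1_{x>\xi}K^\downarrow)+\tr(\mathbf 1_{x<\xi}K^\uparrow)-\tr E^2 .
\]
By \eqref{split}, after a conjugation, $|E(x,y)|\le Ce^{-|x-\xi|}$ uniformly in $y$ and $N$. So both moments converge, locally uniformly in $(t,\xi)$, to the same expressions for the kernel \eqref{pearcey}.

In the limit, let $t<0$, $|\xi|\le a|t|$ and $w_0=\xi/t$. Take $z$ on the line $\re z=w_0$, and $w$ on the rays $w_0\pm(1+re^{\pm i\pi/6})$. This gives
\[
|E(x,y)|\le C_a\,e^{-|t|/2}e^{-|x-\xi|}e^{(y-x)w_0}.
\]
Hence
\begin{equation}\label{wedge}
\lim_N\E\,n(t,\xi)^2\le C_a\,e^{-|t|/2}\qquad(t<0,\ |\xi|\le a|t|).
\end{equation}

\emph{Tightness.} Let $t_N\to t$. Along a subsequence, each log-concave variable $y_j(t_N)$ is either tight or leaves every compact set in probability. The tight indices form an interval, symmetric under $j\mapsto1-j$. It is infinite, because $n(t_N,0)$ is tight and the limit has infinitely many points. So every $y_j(t_N)$ is tight.

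The means are equicontinuous. Indeed, suppose also $t'_N\to t$. By (LC), $y_j(t'_N)-y_j(t_N)$ is asymptotically a constant. By convergence of the two-time kernel, the two limiting point configurations coincide. So their labels differ by a shift of constant sign. The mean of this shift is $\lim\E\big(n(t'_N,0)-n(t_N,0)\big)=0$, so the shift vanishes. With (LC), it follows that the curves are tight for locally uniform convergence.

\emph{Strict ordering.} The two-point function is locally $O(|x-y|^2)$. So the expected time during which a compact window contains two particles within $2\delta$ of each other is $O(\delta^3)$. Each gap is dominated by $\sqrt2$ times a three-dimensional Bessel process. Once it is below $\delta$, it therefore stays below $2\delta$ for a time $\delta^2$, with probability bounded away from zero. So it reaches $\delta$ inside the window with probability $O(\delta)$. Any limit $\PP$ is thus strictly ordered, and hence Gibbs.

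\emph{The hypotheses.} The Bessel bound gives (A). If (B) failed, there would be $s<t$ and $\lambda<1$ such that, with positive probability, $(-\lambda R,\lambda R)$ contains at time $t$ at least as many points as $(-R,R)$ does at time $s$, for all large $R$. This contradicts \cite{DXZ}. By (LC), $\PP_0(t)-\E\PP_0(t)=o(|t|)$ almost surely. By \eqref{wedge}, $\E\PP_0(t)/|t|\to+\infty$ as $t\to-\infty$. The curve $\PP_1$ is symmetric, and (C) follows.
\end{proof}

\end{document}
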